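# The endpoint $\ell^p$-improving estimate for discrete spherical averages holds without loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han and Yang proved that the average over a lattice sphere of radius $R$ in $\mathbb Z^d$, $d\ge4$, has $\ell^p\to\ell^{p'}$ norm $O_\varepsilon(R^{-d(2/p-1)+\varepsilon})$ for $(d+2)/d\le p\le2$. We remove the factor $R^\varepsilon$ in the whole range, including the endpoint. We determine the $\ell^p\to\ell^q$ norm up to constants for all $p\le q$ and all radii, and for all integral ellipsoids when $d\ge5$. Below the endpoint we find the $\ell^p\to\ell^{p'}$ norm asymptotically. We do the same in dimension three for $p<8/5$.

## 1. Introduction

Let $Q$ be a positive definite quadratic form in $d$ variables with integer coefficients, and let $\lambda=R^2$ be a positive integer represented by $Q$. Put
$$S=S_\lambda=\{x\in\mathbb Z^d:Q(x)=\lambda\},\qquad N=|S|,\qquad Af=N^{-1}\,1_S*f .$$
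For finite $E,F\subset\mathbb Z^d$ let
$$I(E,F)=\#\{(x,y)\in E\times F:x-y\in S\}.$$
Implied constants may depend on $Q$, on the Lebesgue exponents and on $\varepsilon$, but never on $\lambda$.

### Previous results

Take $Q=|x|^2$ and $d\ge4$, with $4\nmid\lambda$ if $d=4$. The basic problem is the scale-free inequality
$$\|A\|_{\ell^p\to\ell^{p'}}\lesssim R^{-d(2/p-1)}.\tag{1.1}$$
A point mass shows that it fails for $p<(d+2)/d$.

- Hughes [Hu] proved (1.1) for $d\ge5$ and $d/(d-2)<p\le2$. He also proved it with a loss $R^\varepsilon$ for $p\ge(d+1)/(d-1)$, taking $\lambda$ odd if $d=4$.
- Kesler and Lacey [KL] proved it for $p>(d+1)/(d-1)$, with a constant depending on the number of prime factors of $\lambda$.
- Han and Yang [HY] reached the full range $(d+2)/d\le p\le2$, with a loss $R^\varepsilon$.

To my knowledge, (1.1) with a uniform constant was not known for any $p<d/(d-2)$. In dimension four this means every $p<2$.

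### New results

We consider two cases.

- **(A)** $d\ge5$ and $Q$ is arbitrary. Put $V=R^d$.
- **(B)** $d=4$ and $Q=|x|^2$. Put $V=\lambda_{\rm odd}^2$, where $\lambda_{\rm odd}$ is the odd part of $\lambda$. Thus $V\asymp R^4$ if $4\nmid\lambda$.

In case (A) it is classical that $N\asymp R^{d-2}$ for all represented $\lambda$; see [Iw, Chapter 11]. In case (B), Jacobi's formula gives $N=8\sum_{g\mid\lambda,\,4\nmid g}g$. In both cases
$$V^{(d-2)/d}\lesssim N\lesssim V^{(d-2)/d+\varepsilon}.\tag{1.2}$$

**Theorem 1.** *Assume (A) or (B).*

*(i) For all $1\le p\le q\le\infty$,*
$$\|A\|_{\ell^p\to\ell^q}\asymp V^{1/q-1/p}+N^{-1/p}+N^{-1/q'}.$$

*(ii) For $(d+2)/d\le p\le2$ we have $\|A\|_{\ell^p\to\ell^{p'}}\asymp V^{1-2/p}$. In particular, (1.1) holds without loss in this closed range. For $(d+2)/d\le p<2$ we have the stronger Lorentz estimate*
$$\|Af\|_{\ell^{p',1}}\lesssim V^{1-2/p}\|f\|_{\ell^{p,\infty}}.$$

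*(iii) For $1\le p<(d+2)/d$ there is $c=c(d,p)>0$ such that*
$$\|A\|_{\ell^p\to\ell^{p'}}=(1+O(N^{-c}))\,N^{-1/p}.$$

We deduce this from an incidence bound whose exponent is strictly larger than the critical exponent $d/(d+2)$ of [HY].

**Theorem 2.** *Assume (A) or (B), and let $\gamma=\frac{4d+1}{4d+9}$. For all finite $E,F\subset\mathbb Z^d$,*
$$I(E,F)\lesssim|E|+|F|+NV\Big(\frac{|E||F|}{V^2}\Big)^{\gamma}.\tag{1.3}$$

The improving estimates cited above do not cover $d=3$. There we prove the following.

**Theorem 3.** *Let $d=3$ and $Q=|x|^2$. For $1\le p\le q\le\infty$ and $\varepsilon>0$,*
$$\|A\|_{\ell^p\to\ell^q}\lesssim N^{(5/2-\varepsilon)(1/q-1/p)}+N^{-1/p}+N^{-1/q'}.$$
*For $1\le p<8/5$ there is $c=c(p)>0$ such that $\|A\|_{\ell^p\to\ell^{p'}}=(1+O(N^{-c}))N^{-1/p}$.*

The expected critical exponent for $d=3$ is $5/3$. We do not obtain the expected bound for $8/5<p<2$.

### Method

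We follow Han and Yang in combining the circle method with a count of affinely independent tuples. Their estimates have no room to spare on a whole interval of densities when $d=4$, or where the two methods meet when $d=5,6$. We therefore need power savings, as well as bounds that are uniform in the factorization of $\lambda$.

The main new step is to centre the Ramanujan sums at each prime. This is a Hoeffding decomposition over the primes. It separates out the singular series, and afterwards each rational frequency occurs for very few moduli. A planar lattice point count then saves up to half a power of the cutoff parameter in the $\ell^2$ estimate.

We also use Bourgain's treatment of large values of truncated divisor functions [Bo], and the absorption of the exact sphere from [KLM, HY].

Throughout, $m=|E|$, $n=|F|$, $e(u)=e^{2\pi iu}$, and $\tau$ is the divisor function. Since $S=-S$, the count $I$ is symmetric. Trivially $I(E,F)\le N\min(m,n)$.

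## 2. Geometric estimates

In this section $d\ge3$ and $Q$ is arbitrary. The first lemma is standard; compare [HZ, Lemma 4].

**Lemma 4.** *If $\Pi\subset\mathbb R^d$ is an affine subspace of dimension $k\ge2$, then $|S\cap\Pi|\lesssim R^{k-2+\varepsilon}$.*

*Proof.* Fixing $k-2$ suitable coordinates, each in $O(R)$ ways, reduces us to $k=2$. We may assume that $S\cap\Pi$ contains three points $s,s+u,s+w$. They are not collinear, so the matrix $(u,w)$ has a nonzero $2\times2$ minor $\Delta$.

By Cramer's rule, each point of $S\cap\Pi$ is $s+(z_1u+z_2w)/\Delta$, where $z_1,z_2\in\mathbb Z$ and
$$Q(\Delta s+z_1u+z_2w)=\Delta^2\lambda .$$
Completing squares maps these solutions injectively to integer solutions of $Y_1^2+DY_2^2=M$, with positive integers $D,M\lesssim R^{O(1)}$. The ring of integers of $\mathbb Q(\sqrt{-D})$ has at most $\tau(M)$ ideals of norm $M$ and at most six units. So there are $O(R^\varepsilon)$ solutions. ∎

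Let $L_j$ be the maximum of $|S\cap\Pi|$ over affine subspaces of dimension $j-2$. Then
$$L_2=1,\qquad L_3\le2,\qquad L_j\lesssim R^{j-4+\varepsilon}\quad(j\ge4).$$
For $y\in\mathbb Z^d$ write $\deg_B(y)=|B\cap(y+S)|$.

**Lemma 5.** *For $2\le j\le d-1$ and finite $B\subset\mathbb Z^d$,*
$$\sum_{y:\ \deg_B(y)\ge2L_j}\deg_B(y)^j\lesssim R^{d-j-1+\varepsilon}|B|^j.\tag{2.1}$$
*Consequently*
$$I(E,F)\le2L_jn+O\big(R^{(d-j-1+\varepsilon)/j}\,m\,n^{1-1/j}\big).\tag{2.2}$$

*Proof.* Suppose $\deg_B(y)\ge2L_j$. Choosing points one at a time, we find at least $(\deg_B(y)/2)^j$ affinely independent ordered $j$-tuples in $B\cap(y+S)$.

Conversely, fix such a tuple $(x_1,\dots,x_j)$. The equations $Q(y-x_i)=Q(y-x_1)$ are $j-1$ independent affine conditions on $y$. Thus $y-x_1$ lies in a section of $S$ of dimension $d-j+1\ge2$, and Lemma 4 gives (2.1). Hölder's inequality gives (2.2). ∎

In low dimensions we need more. The exponents in the next proof are those of Fox, Pach, Sheffer, Suk and Zahl [FPSSZ]. Mudgal [Mu] used such bounds for lattice spheres, and [HY] uses the case $d=4$.

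**Proposition 6.** *Let $d\in\{3,4,5\}$, and put $\theta_3=\frac7{10}$, $\theta_4=\frac{17}{22}$, $\theta_5=\frac{31}{38}$. If $1\le m\le n$, then*
$$I(E,F)\lesssim R^\varepsilon\big(n+(mn)^{\theta_d}\big).$$

*Proof.* We use two standard facts.

- The complement of the zero set of a nonzero polynomial of degree at most $r$ on $\mathbb R^k$, $r\ge1$, has $O(r^k)$ connected components, called cells [Wa].
- Given $m$ points of $\mathbb R^d$ and $r\ge1$, there is a nonzero polynomial of degree $O(r)$ each of whose cells contains at most $m/r^d$ of the points [GK, Theorem 4.1].

By stereographic projection and the first fact, an ellipsoid meets $O(r^{d-1})$ of these cells.

Put $j=d-1\le4$. By Lemma 5 there is $\Lambda$, with $1\le\Lambda\lesssim R^\varepsilon$, such that for all finite $B,G\subset\mathbb Z^d$,
$$\sum_{\deg_B(y)\ge\Lambda}\deg_B(y)^j\le\Lambda|B|^j,\qquad I(B,G)\le\Lambda\big(|G|+|B||G|^{1-1/j}\big).\tag{2.3}$$

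Let $r=(m^j/n)^{1/(dj-1)}$, and let $C$ be a large constant. There are two terminal cases.

- If $r\le1$, then (2.3) gives $I(E,F)\le2\Lambda n$.
- If $m\le C\Lambda r^d$, then $n\ge m$ gives $m^{(d-1)/(dj-1)}\le C\Lambda$. Hence $I(E,F)\le mn\lesssim\Lambda^{O(1)}n$.

Suppose neither case holds. We perturb the points into general position, as in [AMS]. Move each $x\in E$ to a point $\tilde x$ so that all the new coordinates are algebraically independent over $\mathbb Q$, and $|Q(\tilde x-y)-Q(x-y)|<\frac12$ for all $y\in F$. Since $Q$ is integral,
$$x-y\in S\iff|Q(\tilde x-y)-\lambda|<\tfrac12 .$$

Partition the points $\tilde x$ with parameter $r$. Every square interpolation determinant formed from them is nonzero, so only $O(r^d)$ of them lie on the zero set. Set these aside, together with all points in cells containing fewer than $\Lambda$ points. This sets aside $O(\Lambda r^d)$ points, which is at most $m/2$ if $C$ is large. The remaining set $E'$ is split into $O(r^d)$ blocks $B_i$ with $\Lambda\le|B_i|\le m/r^d$.

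By (2.3), at most $\Lambda$ points $y$ satisfy $\deg_{B_i}(y)=|B_i|$. Let
$$G_i=\{y\in F:0<\deg_{B_i}(y)<|B_i|\}.$$
If $y\in G_i$, then the $i$-th cell, being connected, meets one of the two ellipsoids $Q(\cdot-y)=\lambda\pm\frac12$. Hence $\sum_i|G_i|\lesssim nr^{d-1}$. By (2.3) and Hölder's inequality,
$$I(E',F)\lesssim\Lambda\Big(m+nr^{d-1}+\frac m{r^d}\,r^{d/j}(nr^{d-1})^{1-1/j}\Big)\lesssim\Lambda nr^{d-1}.$$
The last step uses the choice of $r$.

Now repeat the argument with the points set aside, until none remain or a terminal case occurs. The successive values of $r$ decrease geometrically, so
$$I(E,F)\lesssim\Lambda^{O(1)}n+\Lambda\,m^{\frac{(d-1)^2}{d^2-d-1}}\,n^{\frac{d(d-2)}{d^2-d-1}}.$$
The exponent of $m$ is the larger one and $m\le n$. We may therefore replace both exponents by their mean, which is $\theta_d$. ∎

For $d\ge4$ put
$$\kappa=\frac1{1-\gamma}=\frac d2+\frac98,\qquad\sigma=\frac5{2(d-2)},\qquad\beta=\frac{I(E,F)}{mn}\le1 .$$

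**Proposition 7.** *Let $d\ge4$ and $1\le m\le n$. If $I(E,F)\ge4n$ and $\beta\ge R^{-\sigma}$, then*
$$\beta^\kappa mn\lesssim R^{d-9/4}=R^{2d-2\kappa}.$$

*Proof.* Take $\varepsilon$ small in terms of $d$. Let $j$ be the largest integer in $[2,d-1]$ with $\beta m\ge4L_j$. It exists because $L_2=1$. By (2.2),
$$\beta^jn\lesssim R^{d-j-1+\varepsilon}.\tag{2.4}$$

*Case $j=2$.* Here $\beta m<4L_3\le8$, so $\beta^3mn\lesssim R^{d-3+\varepsilon}$. This suffices because $\kappa\ge3$.

*Case $3\le j\le d-2$.* Here $\beta m<4L_{j+1}\lesssim R^{j-3+\varepsilon}$. Multiplying by (2.4) and using $\beta\le1$ gives
$$\beta^dmn\lesssim R^{d-4+2\varepsilon}.\tag{2.5}$$
Since $0<\sigma(d-\kappa)<5/4$, this implies $\beta^\kappa mn\lesssim R^{d-11/4+2\varepsilon}$.

*Case $j=d-1$, $d\ge6$.* By (2.4), $mn\le n^2\lesssim R^{2\varepsilon}\beta^{-(2d-2)}$. This suffices because
$$0<\sigma(2d-2-\kappa)<\tfrac{15}4\le d-\tfrac94 .$$

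*Case $j=d-1$, $d\in\{4,5\}$.* By Proposition 6, either $\beta m\lesssim R^\varepsilon$ or $mn\lesssim R^{O(\varepsilon)}\beta^{-1/(1-\theta_d)}$. The first alternative and (2.4) give (2.5) again. The second suffices provided that $\sigma\big(\frac1{1-\theta_d}-\kappa\big)<d-\frac94$. For $d=4$ and $d=5$ this reads
$$\tfrac54\big(\tfrac{22}5-\tfrac{25}8\big)=\tfrac{51}{32}<\tfrac74,\qquad\tfrac56\big(\tfrac{38}7-\tfrac{29}8\big)=\tfrac{505}{336}<\tfrac{11}4.\qquad∎$$

## 3. The circle method with centred Ramanujan sums

In this section we assume (A), or (B) with $\lambda$ odd. Thus $V=R^d$. The letter $p$ denotes a prime and $q$ a modulus. Write $t(x)=Q(x)-\lambda$, and let
$$c_q(t)=\sum_{a\in(\mathbb Z/q)^\times}e(at/q).$$

**Proposition 8.** *Let $0<\varepsilon<1/2$, $R\ge R_0(Q,\varepsilon)$ and $1\le X\le R^{1-\varepsilon}$. Then*
$$I(E,F)\lesssim NR^{-d}X^{1+\varepsilon}mn+N\big(X^{-(d-2)/2+\varepsilon}+R^{-1/2+\varepsilon}X^{-(d-4)/2}\big)\sqrt{mn}.$$

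The important feature is that $R^\varepsilon$ occurs only together with the saving $R^{-1/2}$.

### 3.1. An exact expansion

We use the delta symbol of Duke, Friedlander and Iwaniec [DFI], in Heath-Brown's form [HB].

**Lemma 9.** *For large $R$ there are functions $k_q\in C_c^\infty(\mathbb R^d)$, $1\le q\le R$, such that*
$$1_S(x)=\sum_{q\le R}c_q(t(x))\,k_q(x)\qquad(x\in\mathbb Z^d),\tag{3.1}$$
$$|\widehat{k_q}(\xi)|\lesssim R^{d-2}(1+R|\xi|)^{-(d-1)/2}(1+q|\xi|)^{-d-1},\tag{3.2}$$
$$\int_{|x-x_0|\le\rho}|k_q(x)|\,dx\lesssim\rho^{d-1}/R\qquad(x_0\in\mathbb R^d,\ \rho>0).\tag{3.3}$$

*Proof.* Fix a nonzero $\omega\ge0$ in $C_c^\infty(\frac12,1)$, and put $\Omega=\sum_{g\ge1}\omega(g/R)\asymp R$. Pairing complementary divisors gives, for $t\in\mathbb Z$,
$$\Omega\,1_{t=0}=\sum_{g\mid t}\Big(\omega\big(\tfrac gR\big)-\omega\big(\tfrac{|t|}{gR}\big)\Big).$$
Insert $1_{g\mid t}=g^{-1}\sum_{q\mid g}c_q(t)$ to obtain
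$$1_{t=0}=\frac1{\Omega R}\sum_qc_q(t)\,h\Big(\frac qR,\frac t{R^2}\Big),\qquad h(z,y)=\frac{U_1(z)-U_2(|y|/z)}z .$$
Here $U_1(z)=\sum_{j\ge1}\omega(zj)/j$ and $U_2(s)=\sum_{j\ge1}\omega(s/j)/j$. Note that $h(z,y)=0$ when $z\ge1$ and $|y|\le\frac12$.

Let $c_\omega=\int\omega(u)\,du/u$. Apply Poisson summation to $\omega(u)/u$ and to $\omega(1/u)/u$. It shows that $U_1(z)=c_\omega+O(z^2)$ for $z\le1$, and that $U_2-c_\omega$ and all its derivatives decay rapidly at infinity. Also $U_2$ vanishes near $0$.

Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi(0)=1$, and put $g_q(y)=\chi(y)h(q/R,y)$. The preceding facts give $\|g_q^{(i)}\|_1\lesssim_i(R/q)^i$ for all $i\ge0$. Define
$$k_q(x)=(\Omega R)^{-1}g_q\big(Q(x/R)-1\big).$$
Then (3.1) holds.

By the chain rule and the coarea formula, each $q^{|\alpha|}\partial^\alpha k_q\,dx$ is a superposition, of total weight $O_\alpha(R^{d-2})$, of normalized surface measures on the ellipsoids $Q=(1+y)R^2$, $|y|\le\frac12$, multiplied by uniformly smooth functions of $x/R$. Each such measure has Fourier transform $O((1+R|\xi|)^{-(d-1)/2})$ by stationary phase. It also gives mass $O((\rho/R)^{d-1})$ to any ball of radius $\rho$. Taking $|\alpha|\le d+1$ gives (3.2), and taking $\alpha=0$ gives (3.3). ∎

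### 3.2. Centring

Define
$$G(q,\ell)=q^{-d}\sum_{u\bmod q}c_q(t(u))\,e(-\ell\cdot u/q),\qquad\nu_q=G(q,0),$$
$$\tilde c_q(x)=\prod_{p^i\|q}\big(c_{p^i}(t(x))-\nu_{p^i}\big),\qquad\tilde G(q,\ell)=q^{-d}\sum_{u\bmod q}\tilde c_q(u)\,e(-\ell\cdot u/q).$$
Both $c_q$ and $\nu_q$ are multiplicative in $q$. Writing $c_{p^i}(t(x))=\tilde c_{p^i}(x)+\nu_{p^i}$ and expanding the product turns (3.1) into
$$1_S(x)=\sum_{\substack{qv\le R\\(q,v)=1}}\nu_v\,\tilde c_q(x)\,k_{qv}(x).\tag{3.4}$$

Let $\mathbf M$ be the Hessian matrix of $Q$. Let $q^\flat$ be the largest divisor of $q$ all of whose prime factors divide $2\lambda\det\mathbf M$.

**Lemma 10.**

*(a) $|\nu_v|\lesssim1$ and $\sum_v|\nu_v|\lesssim NR^{2-d}$.*

*(b) $|\tilde c_q(x)|\lesssim q^\varepsilon\gcd(q,t(x))$.*

*(c) $|\tilde G(q,\ell)|\lesssim q^{-(d-1)/2+\varepsilon}(q^\flat)^{1/2}$.*

*(d) $\tilde G(q,\ell)=0$ unless every prime factor of $q$ divides the least common denominator of $\ell/q$.*

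*Proof.* For $(a,q)=1$, squaring out gives
$$\Big|\sum_{u\bmod q}e\Big(\frac{aQ(u)-\ell\cdot u}q\Big)\Big|^2\le q^d\,\#\{w\bmod q:\mathbf Mw\equiv0\}\le q^d\det\mathbf M .$$
Hence
$$|G(q,\ell)|\lesssim q^{1-d/2}.\tag{3.5}$$
This gives the first claim of (a), and also the second when $d\ge5$.

When $d=4$, (3.5) gives $\sum_i|\nu_{2^i}|\lesssim1$. For odd $v$, evaluating the Gauss sums gives $\nu_v=v^{-2}c_v(\lambda)$. Since $|c_v(t)|\le\gcd(v,t)$, we get
$$\sum_v|\nu_v|\lesssim\sum_v\frac{\gcd(v,\lambda)}{v^2}\lesssim\sum_{g\mid\lambda}\frac1g=\frac N{8\lambda}.$$
This proves (a).

Each factor of $\tilde c_q(x)$ is $O(\gcd(p^i,t(x)))$, and $\prod_{p\mid q}C\lesssim q^\varepsilon$ for any constant $C$. This proves (b).

By the Chinese remainder theorem, $\tilde G(q,\ell)=\prod_{p^i\|q}\tilde G(p^i,\ell_p)$, where $\ell_p$ is a unit multiple of $\ell$ modulo $p^i$. The factor at $p$ is zero if $\ell\equiv0\pmod{p^i}$, and equals $G(p^i,\ell_p)$ otherwise. This proves (d).

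Finally, suppose $p\nmid2\lambda\det\mathbf M$. Diagonalizing $Q$ modulo $p^i$ and completing squares gives, for some integer $w$,
$$|G(p^i,\ell)|=p^{-id/2}\Big|\sum_{a\in(\mathbb Z/p^i)^\times}\Big(\frac a{p^i}\Big)^de\Big(\frac{-a\lambda+\bar aw}{p^i}\Big)\Big|\le2p^{-i(d-1)/2}.$$
The inequality is the Weil–Salié bound for Kloosterman and Salié sums [Iw, Chapter 4]. Using (3.5) at the remaining primes proves (c). ∎

We also need an elementary count. The number of $g\le Y$ whose prime factors all divide $k$ is at most
$$Y^\varepsilon\prod_{p\mid k}(1-p^{-\varepsilon})^{-1}\lesssim(kY)^\varepsilon.\tag{3.6}$$
Grouping the integers $q$ by the value of $q^\flat$, we deduce that
$$\sum_{q\le Y}q^\flat\lesssim YR^\varepsilon\qquad(1\le Y\le R).\tag{3.7}$$

### 3.3. Proof of Proposition 8

Decreasing $\varepsilon$ enlarges the range of $X$. So we may take $\varepsilon$ small and prove the bound with $O(\varepsilon)$ in the exponents.

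Fix a Schwartz function $\phi$ with $\hat\phi=1$ on the unit ball, and put $\phi_\rho=\rho^{-d}\phi(\cdot/\rho)$. On $\mathbb Z^d$ define
$$K_{\rm lo}=\sum_{\substack{qv\le R,\ (q,v)=1\\q\le X}}\nu_v\,\tilde c_q\cdot(k_{qv}*\phi_{qR/X}),\qquad K_{\rm hi}=1_S-K_{\rm lo}.$$

**Step 1: the size of $K_{\rm lo}$.** By (3.3), $\|k_{qv}*\phi_\rho\|_\infty\lesssim(\rho R)^{-1}$. Let $\tau_X(t)=\#\{1\le g\le X:g\mid t\}$. Then
$$\sum_{q\le X}\gcd(q,t)/q\lesssim\tau_X(t)\log2X .$$
Lemma 10(a),(b) therefore give
$$|K_{\rm lo}(x)|\lesssim NR^{-d}X^{1+\varepsilon}\tau_X(t(x)).\tag{3.8}$$

**Step 2: the Fourier transform of $K_{\rm hi}$.** We claim that
$$\|\widehat{K_{\rm hi}}\|_{L^\infty(\mathbb T^d)}\lesssim N\big(X^{-(d-2)/2+O(\varepsilon)}+R^{-1/2+O(\varepsilon)}X^{-(d-4)/2}\big).\tag{3.9}$$
By (3.4) and Poisson summation,
$$\widehat{K_{\rm hi}}(\xi)=\sum_{\substack{qv\le R\\(q,v)=1}}\nu_v\sum_{\ell\in\mathbb Z^d}\tilde G(q,\ell)\,\widehat{k_{qv}}\Big(\xi-\frac\ell q\Big)\Big[1-1_{q\le X}\,\hat\phi\Big(\frac{R(q\xi-\ell)}X\Big)\Big].$$
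Fix $\xi$, and put $H(q,\ell)=\max(q,R|q\xi-\ell|)$. The bracket is bounded, and it vanishes if $H\le X$. Also $1+R|\xi-\ell/q|\ge H/q$. So (3.2) and Lemma 10(a),(c) give
$$|\widehat{K_{\rm hi}}(\xi)|\lesssim N\sum_{\substack{q\le R,\ \ell\in\mathbb Z^d\\H>X,\ \tilde G(q,\ell)\ne0}}\frac{q^\varepsilon(q^\flat)^{1/2}}{H^{(d-1)/2}(1+|q\xi-\ell|)^{d+1}}.\tag{3.10}$$

By (3.7), the terms with $H>R/6$ contribute $O(R^{-(d-3)/2+2\varepsilon})$ to this sum. This is acceptable because $X\le R$.

Split the other terms into blocks $Y/2<H\le Y$, where $Y=2^iX\le R/3$. Let $\mathcal P$ be the set of pairs $(q,\ell)$ in one block. Since $|q\xi-\ell|\le1/3$, each $q$ occurs at most once in $\mathcal P$. There are two possibilities.

*All the fractions $\ell/q$ are equal.* Their least common denominator is at most $Y$. Lemma 10(d) and (3.6) give $|\mathcal P|\lesssim Y^{2\varepsilon}$. Hence
$$\sum_{\mathcal P}(q^\flat)^{1/2}\lesssim Y^{1/2+2\varepsilon}.$$

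*Two of the fractions differ,* say in the first coordinate. The points $(q,\ell_1)$ and the origin are then $|\mathcal P|+1\ge3$ distinct points of $\mathbb Z^2$, not all collinear. They lie in the parallelogram
$$\{(u,w):|u|\le Y,\ |u\xi_1-w|\le Y/R\},$$
which has area $4Y^2/R$. By Pick's theorem, their convex hull has area at least $(|\mathcal P|-1)/2\ge|\mathcal P|/4$. Thus $|\mathcal P|\le16Y^2/R$. Cauchy–Schwarz and (3.7) now give
$$\sum_{\mathcal P}(q^\flat)^{1/2}\lesssim Y^{3/2}R^{-1/2+\varepsilon}.$$

In either case the block contributes
$$O\big(Y^{-(d-2)/2+3\varepsilon}+R^{-1/2+2\varepsilon}Y^{-(d-4)/2}\big)$$
to the sum in (3.10). The first terms sum geometrically, and there are $O(\log R)$ blocks. This proves (3.9).

**Step 3: large values of $\tau_X$.** Let $\psi(x)=\prod_i(1-|x_i|/W)_+$. Choose the integer $W\asymp R$ so large that $\psi\ge\frac12$ on $S$. Put
$$\mathcal B=\{x\in\mathbb Z^d:|x|_\infty\le W,\ t(x)\ne0,\ \tau_X(t(x))>X^\varepsilon\}.$$
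We claim that
$$|\mathcal B|\lesssim R^dX^{-d-3}.\tag{3.11}$$
Fix an integer $k\ge(d+4)/\varepsilon$. By Chebyshev's inequality it suffices to show that
$$\sum_{|x|_\infty\le W,\ t(x)\ne0}\tau_X(t(x))^k\lesssim R^dX .$$

If $X^k>R$, the divisor bound gives $\tau(|t(x)|)^k\lesssim R^{1/k}\le X$, and we are done.

If $X^k\le R$, expand the $k$-th power and group the tuples of divisors by their least common multiple $g\le X^k$. The proportion of residues $x\bmod g$ with $g\mid t(x)$ is $g^{-1}\sum_{v\mid g}\nu_v\lesssim\tau(g)/g$. Since $g\le R$, the sum is
$$\lesssim R^d\sum_{g\le X^k}\frac{\tau(g)^{k+1}}g\lesssim R^dX .$$
This proves (3.11).

**Step 4: conclusion.** The function $\hat\psi$ is a product of Fejér kernels, so $\|\widehat{\psi K_{\rm hi}}\|_\infty\le\|\widehat{K_{\rm hi}}\|_\infty$. Since $\frac12 1_S\le\psi K_{\rm lo}+\psi K_{\rm hi}$, Plancherel's theorem gives
$$\tfrac12I(E,F)\le\sum_{x\in E,\,y\in F}|\psi K_{\rm lo}|(x-y)+\|\widehat{K_{\rm hi}}\|_\infty\sqrt{mn}.$$
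We split the sum according to the position of $x-y$, using (3.8) and $\tau_X\le X$.

- On $S$ we have $|K_{\rm lo}|\lesssim NR^{-d}X^{2+\varepsilon}\le NR^{2-d-\varepsilon}$. By (1.2), $|K_{\rm lo}|\le\frac14$ there once $R$ is large. These terms contribute at most $\frac14I(E,F)$, which we absorb on the left.
- By (3.11), $\|K_{\rm lo}1_{\mathcal B}\|_1\lesssim NX^{-d}$. These terms contribute $O(NX^{-d}\sqrt{mn})$.
- Elsewhere $|\psi K_{\rm lo}|\lesssim NR^{-d}X^{1+2\varepsilon}$. These terms contribute $O(NR^{-d}X^{1+2\varepsilon}mn)$.

Together with (3.9), this proves Proposition 8. ∎

## 4. Proof of Theorem 2

First assume (A), or (B) with $\lambda$ odd. We may suppose that $1\le m\le n$ and $I(E,F)\ge4n$. Put
$$\delta=\frac{mn}{R^{2d}},\qquad\Gamma=\frac{R^d\,I(E,F)}{Nmn}.$$
By (1.2), $\Gamma\lesssim\beta R^2$. Since $I(E,F)=NR^d\delta\Gamma$ and $\gamma=1-1/\kappa$, it suffices to prove
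$$\Gamma^\kappa\delta\lesssim1.\tag{4.1}$$

If $\beta\ge R^{-\sigma}$, this follows from Proposition 7. So we may assume that $\Gamma\lesssim R^{2-\sigma}$.

The trivial bound $I(E,F)\le N\sqrt{mn}$ says that $\Gamma^2\delta\le1$. We may therefore also assume that $\Gamma$, and hence $R$, exceeds a large constant.

Fix $\varepsilon$ small in terms of $d$, and apply Proposition 8 with $X=\min(\Gamma,R)^{1-\varepsilon}$. Since $X^{1+\varepsilon}\le\Gamma^{1-\varepsilon^2}$, the first term can be absorbed on the left. This leaves
$$\Gamma^2\delta\lesssim X^{-(d-2)+2\varepsilon}+R^{-1+2\varepsilon}X^{-(d-4)}.$$

If $\Gamma\ge R$, we obtain
$$\Gamma^\kappa\delta\lesssim R^{(2-\sigma)(\kappa-2)-(d-3)+O(\varepsilon)}=R^{-\frac5{16(d-2)}+O(\varepsilon)}\le1 .$$

If $\Gamma<R$, we obtain
$$\Gamma^\kappa\delta\lesssim\Gamma^{\kappa-d+O(\varepsilon)}+R^{-1+O(\varepsilon)}\Gamma^{25/8-d/2}.$$
The first term is bounded because $\kappa<d$. For $d\ge5$ the second is at most $R^{-3/8+O(\varepsilon)}$. For $d=4$ we have $\Gamma\lesssim R^{3/4}$, so the second is $O(R^{-5/32+O(\varepsilon)})$. This proves (4.1).

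It remains to treat even $\lambda$ in case (B). We use the following observation.

**(∗)** If (1.3) holds for a set $S$ with some $\gamma\ge\frac12$, then it holds with the same parameters for $JS$, where $J$ is any nonsingular integer matrix.

To see this, split $E$ and $F$ into cosets of $J\mathbb Z^d$, with parts of sizes $m_i$ and $n_i$, and use $\sum_i(m_in_i)^\gamma\le(mn)^\gamma$.

In $\mathbb Z^4$ we have $S_{4\mu}=2S_\mu$ for even $\mu$. Also, the coordinates of a vector of even squared length split into two pairs of equal parity. So for every $\mu$, the set $S_{2\mu}$ is the union of three coordinate permutations of the image of $S_\mu$ under
$$x\mapsto(x_1+x_2,\ x_1-x_2,\ x_3+x_4,\ x_3-x_4).$$
Hence $S_\lambda$ is a union of at most nine sets $JS_{\lambda_{\rm odd}}$, and (∗) completes the proof. ∎

## 5. From incidences to operator norms

Write $a=1/p$ and $b=1/q'$. Let $T=NA$ be convolution with $1_S$.

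**Proposition 11.** *Let $S=-S\subset\mathbb Z^d$ have $N\ge1$ elements. Suppose that (1.3) holds with some $V\ge1$ and $\gamma\in(\frac12,1)$. Suppose also that, for some $a_1\in(\frac12,\gamma)$ and $c>0$,*
$$V^{1-2a_1}\lesssim N^{-a_1-c},\qquad|S\cap(S+z)|\lesssim N^{1-c}\quad(z\ne0).\tag{5.1}$$
*Put $\Phi=V^{1-a-b}+N^{-a}+N^{-b}$. Then:*

*(i) $\|A\|_{\ell^{p,\infty}\to\ell^{q,1}}\lesssim\Phi$ when $(a,b)$ lies in the open triangle $\mathcal T$ with vertices $(1,0)$, $(0,1)$, $(\gamma,\gamma)$.*

*(ii) $\|A\|_{\ell^p\to\ell^q}\lesssim\Phi$ for all $1\le p\le q\le\infty$.*

*(iii) For each $1\le p\le1/a_1$ there is $c'>0$ with $\|A\|_{\ell^p\to\ell^{p'}}=(1+O(N^{-c'}))N^{-1/p}$.*

*Proof.* (i) Let $f,g\ge0$ be finitely supported, with $k$-th largest values at most $k^{-a}$ and $k^{-b}$ respectively. By Lorentz duality it suffices to show that $\langle Tf,g\rangle\lesssim N\Phi$.

For $m=1,2,4,\dots$, let $E_m$ be the set of positions of the values of $f$ with rank in $[m,2m)$. Define $F_n$ from $g$ in the same way. Then
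$$\langle Tf,g\rangle\le\sum_{m,n}m^{-a}n^{-b}I(E_m,F_n).$$
Put $u=m/V$ and $w=n/V$. By (1.3) and the trivial bound,
$$I(E_m,F_n)\lesssim\min\{\max(m,n),Nm,Nn\}+NV\min\{u,w,(uw)^\gamma\}.$$

Because $(a,b)$ is an interior point of the triangle,
$$u^{-a}w^{-b}\min\{u,w,(uw)^\gamma\}\le\exp\big(-c_1(|\log u|+|\log w|)\big)$$
for some $c_1>0$. So the second term contributes $O(NV^{1-a-b})$.

For the first term, the pairs with $m\le n$ contribute at most
$$\sum_mm^{-a}\sum_nn^{-b}\min(n,Nm)\lesssim N^{1-b}\sum_mm^{1-a-b}\lesssim N^{1-b}.\tag{5.2}$$
Here we used $0<b<1$ and $a+b>1$. By symmetry, the other pairs contribute $O(N^{1-a})$.

(ii) On the edge $a+b=1$ the norm of $A$ is at most $1$. At $(1,1)$ it is $N^{-1}$. At $(a_1,a_1)$ it is $O(N^{-a_1})$, by (i) and (5.1).

The Riesz–Thorin theorem gives the bound $O(N^{-b})$ on the closed triangle with vertices $(1,0)$, $(a_1,a_1)$, $(1,1)$. It gives $O(N^{-a})$ on the mirror image of that triangle. These two triangles, $\mathcal T$, and the edge $a+b=1$ cover all pairs $p\le q$.

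(iii) A point mass gives the lower bound $N^{-1/p}$. For the upper bound, interpolation with $p=1$ reduces us to $a=a_1$.

Let $f,g\ge0$ be finitely supported, with $\|f\|_p=\|g\|_p=1$. Let $M\asymp N^\eta$ be a power of two, where $\eta>0$ is small. Write $f=f_1+f_2$, where $f_1$ keeps the $M-1$ largest values of $f$. Split $g$ in the same way.

Clearly $\langle Tf_1,g_1\rangle\le M^2$. For the pair $f_2,g_2$, only terms with $m,n\ge M$ occur in the proof of (i). So (5.2) and (5.1) give
$$\langle Tf_2,g_2\rangle\lesssim N^{1-a}\big(M^{1-2a}+N^{-c}\big).$$

Only $O(M^2N^{1-c})$ points lie in more than one translate $x+S$ with $x\in\operatorname{supp}f_1$. At those points $Tf_1\le M$. Since $\|f_1\|_{p'}\le\|f_1\|_p$, it follows that
$$\|Tf_1\|_{p'}\le N^{1-a}\big(\|f_1\|_p+O(M^3N^{-c(1-a)})\big).$$
The same holds for $g_1$. For small enough $\eta$ we conclude that
$$N^{a-1}\langle Tf,g\rangle\le\|f_1\|_p\|g_2\|_p+\|f_2\|_p\|g_1\|_p+O(N^{-c'}).$$
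Since $p\le2$, we have $\|f_1\|_p^2+\|f_2\|_p^2\le1$, and likewise for $g$. By Cauchy–Schwarz, the right side is at most $1+O(N^{-c'})$. ∎

**Proof of Theorem 1.** Theorem 2 gives (1.3). By (1.2), the first condition in (5.1) holds for every $a_1\in(\frac d{d+2},\gamma)$.

For the second condition, note that $S\cap(S+z)$ lies in a hyperplane. By Lemma 4 it has $O(R^{d-3+\varepsilon})$ points, while $N\gtrsim R^{d-2}$. In case (B) we first use $S_{4\mu}=2S_\mu$, for even $\mu$, to reduce this check to $8\nmid\lambda$.

Proposition 11 now gives the upper bound in (i). Taking $a_1$ close to $d/(d+2)$, it also gives (iii).

We turn to the lower bounds in (i). A point mass gives $N^{-1/q'}$, and duality gives $N^{-1/p}$. Moreover, $S$ is contained in a set
$$B=2^k\big([-W,W]^d\cap\mathbb Z^d\big),\qquad W\asymp V^{1/d},$$
with $k=0$ in case (A). Then $A1_{B+B}=1$ on $B$, which gives the lower bound $\gtrsim V^{1/q-1/p}$.

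Finally, let $(d+2)/d\le p\le2$. By (1.2), $N^{-1/p}\lesssim V^{1-2/p}$. If $p<2$, then $(1/p,1/p)\in\mathcal T$, because $d/(d+2)<\gamma$. So (ii) follows from (i) and Proposition 11(i). ∎

**Proof of Theorem 3.** Let $1\le m\le n$. If $n\le m^2$, then $n\le(mn)^{2/3}$, and we apply Proposition 6. If $n\ge m^2$, then $mn^{1/2}\le(mn)^{2/3}$, and we apply (2.2) with $j=2$. In both cases
$$I(E,F)\lesssim m+n+R^\varepsilon(mn)^{7/10}.$$
Lemma 4 also gives $|S\cap(S+z)|\lesssim R^\varepsilon$ for $z\ne0$.

If $4\nmid\lambda$ and $S\ne\emptyset$, the theorems of Gauss and Siegel give $N\gtrsim R^{1-\varepsilon}$, with an ineffective constant; see [Iw, Chapter 11]. For such $\lambda$ we may replace $R^\varepsilon$ by $N^\varepsilon$ in both estimates. Since $S_{4\mu}=2S_\mu$ in $\mathbb Z^3$, the resulting estimates hold for every represented $\lambda$, by (∗).

Thus (1.3) holds with $\gamma=7/10$ and $V=N^{5/2-\varepsilon}$, for every small $\varepsilon>0$. For each $a_1\in(\frac58,\frac7{10})$, condition (5.1) holds once $\varepsilon$ is small enough. Parts (ii) and (iii) of Proposition 11 complete the proof. ∎
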